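\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{theorem}

{\theorembodyfont{\slshape}
  \newtheorem{thm}{Theorem}[section]
  \newtheorem{cor}[thm]{Corollary}
  \newtheorem{lem}[thm]{Lemma}
  \newtheorem{prop}[thm]{Proposition}
}

\newcommand{\proof}{\noindent{\bf Proof:\ }}
\newcommand{\Endproof}{\hspace*{\fill}$\Box$\vspace{1ex}}

\makeatletter
\renewcommand{\subsection}{\@startsection{subsection}{2}%
  {\z@}{-3.25ex plus -1ex minus-.2ex}{-1em}{\bf}}
\makeatother

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Qb}{\bar{\mathbb{Q}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Bs}{\mathsf{B}}
\newcommand{\Ds}{\mathsf{D}}
\newcommand{\Es}{\mathsf{E}}
\newcommand{\Vs}{\mathsf{V}}
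\newcommand{\GL}{{\rm GL}}
\newcommand{\an}{^{\rm an}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{Stable reduction and heights in $p$-adic towers of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  Let $X_n$ be the curve of level $p^n$ attached to a $p$-adic local system on
  a curve over $\Qb$. We show that the Higgs field of the local system
  determines the size of every maximal disk in the stable model of $X_n$, up
  to a factor independent of $n$. We deduce that the stable Faltings height of
  $X_n$ is $(c+o(1))\,g(X_n)\log p^n$, where $c$ is given by an explicit
  formula in the orders of the zeroes of the Higgs field. For a local system
  coming from a family of varieties, these are the zeroes of the
  Kodaira--Spencer map.
\end{abstract}

\section{Introduction}

\subsection{}

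Let $U$ be a smooth connected curve over $\Qb$, with smooth compactification
$X$ and set of cusps $S:=X-U$. We assume that $\chi:=2g(X)-2+\abs{S}$ is
positive. Fix a prime $p$ and a continuous representation
\[
     \rho:\pi_1(U)\to\GL_N(\ZZ_p)
\]
with infinite image. The kernel of $\rho$ modulo $p^n$ defines a connected
Galois cover $U_n\to U$. We write $X_n$ for the smooth compactification of
$U_n$, $g_n$ for its genus and $h(X_n)$ for the stable Faltings height of its
jacobian. We assume that the local monodromy at every cusp has infinite order.
Unless $g_n\leq 1$ for all $n$, this can be arranged by passing to $U_2$ and
filling in the cusps with trivial monodromy.

An embedding $\iota:\Qb\to\CC_p$ turns $\rho$ into a local system on a
$p$-adic curve. This local system has a {\sl Higgs field} $\theta_\iota$, also
called its geometric Sen operator (see \S \ref{sen}). Either $\theta_\iota=0$,
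or it has finitely many zeroes $z\in U(\CC_p)$, with multiplicities $m_z\geq
1$ (Proposition \ref{zeroprop}). We put $c(\theta_\iota):=0$ in the first case
and
\begin{equation} \label{ceq}
    c(\theta_\iota):=\frac13-\frac{1}{6\chi}\sum_z\frac{m_z^2}{m_z+1}
\end{equation}
in the second case, where we will see that $1/6<c(\theta_\iota)\leq 1/3$.

The set of embeddings $\iota$ carries a unique Galois invariant probability
measure $d\iota$. We say that the tower $(X_n)$ is {\sl defined over a number
  field $F$} if $U$ has a model $U_F$ such that the kernels of $\rho$ modulo
$p^n$ are all normal in $\pi_1(U_F)$. This holds if $\rho$ extends to
$\pi_1(U_F)$.

\begin{thm} \label{mainthm}
  Put $c:=\int c(\theta_\iota)\,d\iota$. As $n\to\infty$ we have
  \[
       h(X_n)=(c+o(1))\,g_n\log p^n.
  \]
  If the tower is defined over a number field $F$, then $c(\theta_\iota)$
  depends only on $\iota|_F$, and
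  \[
       h(X_n)=c\,g_n\log p^n+O(g_n).
  \]
  In this case $h(X_n)/g_n$ is bounded if and only if $\theta_\iota=0$ for all
  $\iota$.
\end{thm}

If $\rho$ comes from geometry, then $c$ can be computed over the complex
numbers.

\begin{cor} \label{geomcor}
  Suppose that $\rho$ is the monodromy representation of
  $R^if_*\ZZ_p/\text{torsion}$, for a smooth projective morphism $f:Z\to U$.
  Let $\sum m_z\,z$ be the divisor of zeroes on $U$ of the Kodaira--Spencer
  map ${\rm gr}\,\nabla$ of the Hodge bundles of weight $i$. Then
  $h(X_n)=c\,g_n\log p^n+O(g_n)$, with $c$ given by \eqref{ceq}. In particular,
  $c$ is a rational number independent of $p$, and $c=1/3$ if and only if the
  period map is an immersion.
\end{cor}

The corollary covers the curves of level $p^n$ of any non-isotrivial family of
abelian varieties. For modular curves and Shimura curves over $\QQ$ it gives
$c=1/3$, also when $p$ divides the discriminant.

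At the other extreme, let $S=\emptyset$ and $N=1$. Then $\theta_\iota$ is a
differential form. If it is nonzero, then
\[
    (g(X)-1)\,c(\theta_\iota)=\frac1{12}\sum_z\frac{m_z(m_z+2)}{m_z+1}.
\]
The same expression occurs in the formula of Eskin, Kontsevich and Zorich for
sums of Lyapunov exponents (\cite{EKZ}).

\subsection{} \label{introlocal}

The height is an invariant of the stable model, and the covers $X_n\to X$ are
wild at $p$. Arzdorf and Wewers (\cite{AW}) construct the semistable reduction
of a wild cover by examining its behaviour over disks. In the solvable case
their method is explicit. But it treats one step of prime degree at a time,
and it gives no estimates as the number of steps grows. Our main local result
provides such estimates, for all layers of the tower at once.

Let us work over $\CC_p$, with $\abs{p}=1/p$. A point $x\in U(\CC_p)$ lies in
a unique maximal open disk $\Ds_x\subset U\an$. These disks are the connected
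components of the complement of the skeleton of the stable model (\S
\ref{schwarz}). Choose $y\in U_n(\CC_p)$ above $x$. Let $t$ and $s$ be {\sl
  parameters} for $\Ds_x$ and $\Ds_y$, i.e.\ isomorphisms with the open unit
disk, vanishing at $x$ and $y$. The number
\[
      R_n(x):=\abs{dt/ds}(y)
\]
is the conformal radius of $\Ds_y$, measured on $X$. It depends on the stable
model of $X_n$. By contrast,
\[
   r_n(x):=\sup\Big\{\,r<1 \;\Big|\; r\cdot\sup_{\abs{t}\leq r}
              \abs{\theta(\partial_t)}\leq p^{-n}\,\Big\}
\]
is defined by the Higgs field $\theta$ on the base curve.

\begin{thm} \label{diskthm}
  Assume that $\rho\equiv 1\pmod{p^{10}}$. Then for all $n\geq 10$ and all
  $x\in U(\CC_p)$ we have
  \[
        p^{-4}\,r_n(x)\;\leq\; R_n(x)\;\leq\; r_n(x).
  \]
\end{thm}

The exponents $10$ and $4$ do not depend on the curve, the rank or the prime.
For an arbitrary $\rho$ one applies the theorem over $U_{10}$.

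\subsection{}

The stable reduction in a wild tower has been worked out in special cases,
notably for Fermat curves (\cite{CM}) and modular curves (\cite{Weinstein}).
Asymptotic formulas for heights have likewise been obtained one family at a
time. Building on \cite{MU}, Jorgenson and Kramer (\cite{JK}) showed that
$h(X_0(M))\sim\frac13\,g\log M$ for squarefree $M$ prime to $6$. For other
modular curves see \cite{Mayer}, \cite{GP}, \cite{BC}, and for the curves
$y^2=x^M-1$ see \cite{Wilms}. In the recent preprints \cite{Large} and
\cite{X0pr}, the contribution of the stable model at primes whose square
divides the level remains an obstacle. For general covers there are the
polynomial upper bounds of Javanpeykar (\cite{Jav}). We know of no earlier
asymptotic formula for a general local system.

Theorem \ref{diskthm} is a geometric analogue of Sen's theorem on ramification
in $p$-adic Lie extensions (\cite{Sen}). Its closest precursor known to us is
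Lepage's study of $\mu_{p^n}$-torsors near a zero of a logarithmic differential
(\cite{Lepage}), where the radius $p^{-n/(m+1)}$ already appears.

\subsection{}

Here is an outline of the proof. We apply the arithmetic Riemann--Roch theorem
to $X_n$, with a metric at infinity which is essentially pulled back from $X$.
All terms turn out to be $O(g_n)$, except for the contribution of $p$ to the
self-intersection of the dualizing sheaf. This contribution is the energy of
the function $-\log R_n$ (\S \ref{heights} and \S \ref{disks}).

To compute an energy up to a bounded error it suffices to know the function up
to a bounded error. So we never need the components of the stable reduction.
What we need is Theorem \ref{diskthm}, which is proved in \S \ref{higgs}.

If a local system on a disk is constant modulo $p^k$, then it is abelian modulo
$p^{2k}$, and it is given there by Kummer equations. We show that the Higgs
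field approximates the logarithmic derivatives of these equations. If the Higgs
field is small, we can therefore pass from $p^k$ to $p^{k+1}$ by shrinking the
disk very slightly. The losses form a convergent series, and this is why the
constants are absolute. Finally, near a zero of order $m$ the radius $r_n$
grows from $p^{-n}$ to $p^{-n/(m+1)}$, which accounts for the sum in
\eqref{ceq} (\S \ref{zeroes}).

Our results do not identify the special fiber of the stable model, and we keep
the prime $p$ fixed. If $S\neq\emptyset$ then $c>0$ (see \S \ref{zeroes}). For
$S=\emptyset$ we do not know whether $c=0$ can occur.

\section{Heights of covers} \label{heights}

\subsection{} \label{setup}

The Higgs field commutes with pullback. So replacing $U$ by $U_{10}$ multiplies
$\chi$ and the sum in \eqref{ceq} by the same number. From now on we assume that
\[
     \rho\equiv 1\pmod{p^{10}},\qquad n\geq 10.
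\]
We write $\phi:Y:=X_n\to X$ for the cover, $d$ for its degree and
$S_Y:=\phi^{-1}(S)$. The Galois group of $\phi$ is a $p$-group, and
$\log_pd\leq N^2n$.

A matrix congruent to $1$ modulo $p^k$ but not modulo $p^{k+1}$ has order
$p^{n-k}$ modulo $p^n$, for $n\geq k\geq 2$. Hence $d$ and the ramification
indices $e_P$ of the points $P\in S_Y$ are bounded below by a positive constant
times $p^n$. Since $2g_n-2=d\chi-\abs{S_Y}$, we get
\begin{equation} \label{genuseq}
     g_n\asymp d,\qquad n\,g_n=\tfrac12\,n\,d\,\chi+O(d).
\end{equation}
Implied constants never depend on $n$. We have $L_Y=\phi^*L_X$, where
$L_X:=\Omega_X(S)$ and $L_Y:=\Omega_Y(S_Y)$.

\subsection{} \label{stablemetric}

Let $\ell$ be a prime. We embed $\Qb$ into $\CC_\ell$ and normalize the
valuation by $v(\ell)=1$. For the following facts on Berkovich curves see
\cite{BPR} and \cite{CL}.

The components of the stable reduction of the pointed curve $(Y,S_Y)$ define
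finitely many points of $Y\an$, the {\sl vertices}. Their complement is the
disjoint union of the residue classes, which are open disks and open annuli.
The {\sl skeleton} $\Gamma_Y$ consists of the vertices, the central segments of
the annuli (the {\sl edges}) and the rays running into the cusps (the {\sl
  legs}). By stability, the vertices are exactly the points of $\Gamma_Y$ of
positive genus or of valence at least three. We write $\delta(Y)$ for the sum
of the lengths of the edges.

The logarithmic dualizing sheaf of the stable model defines a metric
$\norm{\cdot}_Y$ on $L_Y$, the {\sl stable metric}. Its curvature is the
positive measure
\[
     \mu_Y=\sum_{y\text{ vertex}}\big(2g(y)-2+{\rm val}(y)\big)\,[y]
\]
of mass $d\chi$. The same notation applies to $(X,S)$.

For $P\in S_Y$, let $s$ and $t$ be parameters for the residue classes of $P$
and $\phi(P)$, vanishing at these points. We define $b_P\in\CC_\ell^\times$ by
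$t=b_Ps^{e_P}+\cdots$.

If $\ell\neq p$, then $d$ is prime to $\ell$ and $\phi$ extends to a tame
admissible cover of the stable models (\cite{Liu}, \S 10.4). Therefore
\begin{equation} \label{tameeq}
   \norm{\cdot}_Y=\phi^*\norm{\cdot}_X,\qquad \delta(Y)\leq d\,\delta(X),
   \qquad v(b_P)=0 \qquad(\ell\neq p).
\end{equation}

Now let $\ell=p$, with embedding $\iota$. The stable metric is invariant under
the Galois group of $\phi$. So there is a continuous piecewise linear function
$u_n$ on $X\an$ such that
\[
     \norm{\cdot}_Y=\phi^*\big(p^{-u_n}\norm{\cdot}_X\big).
\]
For a piecewise linear function $u$, let $\Delta u$ be the measure whose mass
at a point is the sum of the outgoing slopes of $u$. Multiplying a metric by
$p^{-u}$ adds $\Delta u$ to its curvature. Hence $\mu_X+\Delta
u_n=\phi_*\mu_Y/d$ is a positive measure of mass $\chi$. We define
\[
     \E(u):=\int u\,(2\mu_X+\Delta u),\qquad \E_n(\iota):=\E(u_n).
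\]
Multiplying the metric $\norm{\cdot}_X$ by $p^{-u}$ changes the local
self-intersection number by $\E(u)\log p$.

The next proposition contains everything we need to know at $p$.

\begin{prop} \label{keyprop}
  Let $\ell=p$.
  \begin{enumerate}
  \item[\rm(i)] Uniformly in $\iota$ we have $\delta(Y)=O(d)$ and $0\leq
    v(b_P)\leq O(n)$.
  \item[\rm(ii)] We have $0\leq\E_n(\iota)\leq 2\chi(n+4)$. For each $\iota$,
    \[
         \E_n(\iota)=6\chi\,c(\theta_\iota)\,n+O(1).
    \]
  \end{enumerate}
\end{prop}

Part (i) is proved in \S \ref{lengths} and Part (ii) in \S \ref{energy}.

\subsection{} \label{caps}

We turn to the archimedean places. Let $F$ be a number field over which $(X,S)$
has a stable model. For each embedding of $F$ into $\CC$ we fix a smooth
hermitian metric on $L_X$, compatibly with complex conjugation. We require that
$\norm{dz/z}=1$ on a coordinate disk $\abs{z}<2$ around each cusp, these disks
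being disjoint. We give $L_Y$ the pullback metric.

This defines a Riemannian metric on $Y(\CC)-S_Y$ with cylindrical ends, which
we close up as follows. Near a cusp $P$ with $e:=e_P$, write $z=w^e$ and
$\eta:=-\log\abs{z}$. Fix a smooth function $\kappa$ with values in $[0,1]$,
equal to $0$ for $\eta\leq 1$ and to $1$ for $\eta\geq 2$. Put
\[
     \beta:=-\kappa(\eta)\,\log\big(e\sinh(\eta/e)\big)
\]
for $\eta\geq 1$, and $\beta:=0$ outside these ends. We replace $\abs{dz/z}$ by
$\exp(\beta)\abs{dz/z}$. For $\eta\geq 2$ this is the hyperbolic metric
$2\abs{dw}/(1-\abs{w}^2)$, so we obtain a smooth metric on $Y(\CC)$.

On $1\leq\eta\leq 2$, each derivative of $\beta$ is bounded independently of
$e$. Thus the surfaces $Y(\CC)$ have {\sl uniformly bounded geometry}: the
injectivity radius is bounded below, and the curvature and each of its
derivatives are bounded, independently of $n$ and of the complex embedding.

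The function $y:=e\sinh(\eta/e)$ satisfies $y\geq\eta$ and $dy/d\eta\geq 1$.
So the integral of $1+\abs{\beta}$ over the region $\eta\geq 2$ is at most
\[
    2\pi e\int_2^\infty(1+\log y)\,y^{-2}\,dy=O(e).
\]
Since $\sum_Pe_P=d\abs{S}$, we find that
\begin{equation} \label{areaeq}
     \int_{Y(\CC)}(1+\abs{\beta})\,d{\rm Area}=O(d).
\end{equation}

\begin{lem} \label{detlem}
  Consider closed connected surfaces of uniformly bounded geometry. If $A$ is
  the area and $\det'$ the regularized determinant of the Laplacian, then
  $\log\det'=O(A)$.
\end{lem}

\proof Let $\lambda_1\leq\lambda_2\leq\cdots$ be the nonzero eigenvalues and
$H(t):=\sum_j\exp(-\lambda_jt)$. Bounded geometry gives the uniform expansion
$H(t)=A/(4\pi t)+a_0+O(At)$ for $0<t\leq 1$, with $a_0=O(A)$. By the Mellin
transform,
\[
   -\log{\det}'=\int_1^\infty H(t)\,\frac{dt}{t}+O(A).
\]
The integral is positive and at most $H(1)+\sum_j\log^+(1/\lambda_j)$, and
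$H(1)=O(A)$.

To bound the sum we count spanning trees, as in \cite{Lyons}. A discretization
of the surface is a connected graph of bounded valence with $q+1=O(A)$
vertices, $q\geq 1$. By \cite{Mantuano}, the nonzero eigenvalues
$\lambda_1'\leq\cdots\leq\lambda'_q$ of its Laplacian satisfy $\lambda_j\geq
C\lambda_j'$, with a uniform constant $C>0$. The $\lambda'_j$ are bounded, and
their product is at least $1$ by Kirchhoff's theorem. Hence
\[
   \sum_{j\leq q}\log^+(1/\lambda_j')\leq\sum_{j\leq q}\log^+\lambda_j'=O(A).
\]
For $j>q$ we have $\lambda_j\geq C\lambda'_q\geq C$. As only $O(H(1))$
eigenvalues are smaller than $1$, these $j$ also contribute $O(A)$.
\Endproof

\subsection{}

We now deduce Theorem \ref{mainthm} from Proposition \ref{keyprop}. Let
$K\supset F$ be a number field over which $\phi$ and the cusps are defined and
$(Y,S_Y)$ has a stable model. Let $\Y$ be the minimal desingularization of this
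model. All degrees and intersection numbers will be divided by $[K:\QQ]$.

Let $\bar\omega$ be the dualizing sheaf of $\Y$, with the metric constructed in
\S \ref{caps}. Let $\bar L:=\omega(S_Y)$, with the pullback metric. Then $\bar
S:=\bar L-\bar\omega$ is the line bundle $\OO(S_Y)$, and its canonical section
has norm $\exp(\beta)$.

By the arithmetic Riemann--Roch theorem (\cite{Deligne}, \cite{GS}), twelve
times the degree of the determinant of the cohomology of $\omega$, with its
Quillen metric, equals $\bar\omega^2+\delta$ plus an absolute constant times
$2-2g_n$. Here $\delta$ counts the nodes of the fibers of $\Y$. Explicitly, it
is the sum over all $\ell$ of $\log\ell$ times the average of $\delta(Y)$ over
the embeddings into $\CC_\ell$.

The Quillen metric differs from the metric defining the Faltings height by
powers of $\det'$ and of the area, and by a factor $\exp(O(g_n))$. Moreover,
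$\delta=O(d)$ by \eqref{tameeq} and Proposition \ref{keyprop} (i). Using
\eqref{areaeq} and Lemma \ref{detlem}, we obtain
\begin{equation} \label{noethereq}
   12\,h(Y)=\bar\omega^2+O(d)
          =\bar L^2-\bar L\cdot\bar S-\bar\omega\cdot\bar S+O(d).
\end{equation}

For a hermitian line bundle $\bar M$, the number $\bar M\cdot\bar S$ is the sum
of $\sum_P\deg P^*\bar M$ and the average of $-\int\beta\,c_1(\bar M)$ over the
complex embeddings. For $\bar M=\bar L$ and $\bar M=\bar\omega$ the integral is
$O(d)$, by \eqref{areaeq}. The residue trivializes $P^*L$, and
$\norm{dw/w}=1/e_P$. So $\deg P^*\bar L=\log e_P$ and $\bar L\cdot\bar S=O(d)$.

To compute $\deg P^*\bar\omega$, fix an algebraic local coordinate $t_0$ at
$\phi(P)$, independent of $n$. After enlarging $K$ we can choose a formal
coordinate $s_0$ at $P$ with $s_0^{e_P}=t_0$. At a finite place,
$\norm{ds_0}^{e_P}=\abs{b_P}\cdot\norm{dt_0}$, where both norms are taken in
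the dualizing sheaves. At an archimedean place, $\norm{ds_0}\asymp 1$. By
\eqref{tameeq} and Proposition \ref{keyprop} (i), we get $\deg
P^*\bar\omega=O(1+n/e_P)=O(1)$. Hence $\bar\omega\cdot\bar S=O(d)$.

Finally, the metrics on $\bar L$ and $\phi^*\bar L_X$ agree at all places not
dividing $p$. Therefore
\[
    \bar L^2=d\,\bar L_X^2+d\log p\int\E_n(\iota)\,d\iota,
\]
and \eqref{noethereq} becomes
\begin{equation} \label{heighteq}
    12\,h(X_n)=d\log p\int\E_n(\iota)\,d\iota+O(d).
\end{equation}

The function $\E_n$ is locally constant in $\iota$. By Proposition
\ref{keyprop} (ii) and dominated convergence, $c(\theta_\iota)$ is measurable
and the integral is $(6\chi c+o(1))\,n$. Together with \eqref{genuseq}, this
gives the first formula of the theorem.

If the tower is defined over $F$, then each cover $U_n\to U$ is isomorphic to
its conjugates over $F$. So $\E_n(\iota)$, and hence $c(\theta_\iota)$, depends
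only on $\iota|_F$. The integral is then a finite sum and equals $6\chi
cn+O(1)$. This gives the second formula. The last assertion follows because
$c(\theta_\iota)>1/6$ for $\theta_\iota\neq 0$, as shown in \S \ref{energy}.
\Endproof

\section{Maximal disks} \label{disks}

\subsection{} \label{schwarz}

For the rest of the paper we fix $\iota$ and work over $\CC_p$. The following
form of the Schwarz lemma goes back to \cite{Berkovich}, \S 4.5. It applies to
any hyperbolic pointed curve, in particular to $(X,S)$ and $(Y,S_Y)$.

\begin{lem} \label{schwarzlem}
  The image of a nonconstant morphism $f$ from an open disk to $Y\an-S_Y$ does
  not meet $\Gamma_Y$.
\end{lem}

\proof Suppose it does. Closed subdisks are compact, so $f^{-1}(\Gamma_Y)$
contains a point $\xi$ which is minimal for the natural order on the disk. It
is of type 2 or 3.

Every branch at $f(\xi)$ is the image of a branch at $\xi$. A branch at $\xi$
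lying over a branch of $\Gamma_Y$ contains points of $f^{-1}(\Gamma_Y)$
arbitrarily close to $\xi$. By minimality, it must be the branch pointing
towards the boundary of the disk. So $\Gamma_Y$ has valence at most one at
$f(\xi)$, and $f(\xi)$ is a vertex of positive genus. But its residue curve is
dominated by the residue curve $\PP^1$ of $\xi$, a contradiction.
\Endproof

The complement of $\Gamma_Y$ in $Y\an-S_Y$ is a disjoint union of open disks.
By the lemma, these are the maximal disks $\Ds_y$ of \S \ref{introlocal}, and
$\phi(\Ds_y)\subset\Ds_{\phi(y)}$. Hence $\phi^{-1}(\Gamma_X)\subset\Gamma_Y$.
The description of the vertices by genus and valence now shows that a point
above a vertex is a vertex.

If $s$ is a parameter for $\Ds_y$, then $\norm{ds}_Y=1$ on $\Ds_y$. This is
clear if $\Ds_y$ is a residue class. Otherwise $\Ds_y$ lies in an annulus or a
punctured disk, with coordinate $w$, on which $dw/w$ has norm one. We may then
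take $s=w/w(y)-1$. It follows that
\begin{equation} \label{radiuseq}
      R_n(x)=p^{-u_n(x)}\qquad\text{for all }x\in U(\CC_p).
\end{equation}

\subsection{}

We write $\Es_r$ for the closed disk $\abs{t}\leq r$ and $\xi_r$ for its
boundary point. The first part of the next lemma is in the spirit of
\cite{Raynaud}.

\begin{lem} \label{pgrouplem}
  Let $r\in p^\QQ$. Consider a connected Galois cover of $\Es_r$, \'etale
  outside $t=0$, whose Galois group $H$ is a $p$-group. Let $I\subset H$ be an
  inertia group above $t=0$.
  \begin{enumerate}
  \item[\rm(i)] There is only one point above $\xi_r$.
  \item[\rm(ii)] If $I\neq H$, then the inverse image of $\Es_{r/p^2}$ is
    disconnected.
  \end{enumerate}
\end{lem}

\proof Every proper subgroup of $H$ lies in a normal subgroup of index $p$.

If (i) fails, we therefore find a connected subcover of degree $p$ which splits
over $\xi_r$. It then splits over the complement in $\Es_r$ of finitely many
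smaller closed disks. So we can glue it to the trivial cover of the complement
of these disks in $\PP^1$. The result is a finite cover of $\PP^1$ with at most
one branch point. Such a cover is trivial, a contradiction.

If $I\neq H$, we find a connected \'etale Galois subcover of degree $p$. It has
an equation $w^p=1+f$, with $f(0)=0$ and $\abs{f}<1$. On $\Es_{r/p^2}$ we have
$\abs{f}<p^{-2}\leq p^{-p/(p-1)}$, so the subcover splits there.
\Endproof

\subsection{} \label{lengths}

We can now prove Proposition \ref{keyprop} (i). Recall that $\phi$ multiplies
lengths by the local degree. We split the edges of $\Gamma_Y$ into three parts.
The part above the edges of $\Gamma_X$ has length at most $d\,\delta(X)$. This
is $O(d)$ uniformly in $\iota$, because $\delta(X)$ depends only on $\iota|_F$.

\vspace{1ex}\noindent{\sl The part above the legs.}
Let $t$ be a parameter for the residue class of a cusp of $X$. Let $P$ be a
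cusp above it, with inertia group $I$ of order $e$. Let $H_r$ be the stabilizer
of the component of $\phi^{-1}(\Es_r)$ containing $P$. By Lemma
\ref{pgrouplem} (ii), we have $H_r=I$ for $r=1/(pd^2)$.

The component is then given by an equation $w^e=t(1+f)$, with $f(0)=0$ and
$\abs{f}<1$ on $\Es_r$. The unit $1+f$ is an $e$th power on $\Es_{r/(p^2e)}$.
So over the open disk of radius $r_1:=(pd)^{-3}$, the component of $P$ is an
open disk with a parameter $s_1$ such that $t=as_1^e$, where $\abs{a}=r_1$.

By Lemma \ref{schwarzlem}, this disk meets $\Gamma_Y$ only in its ray to $P$.
It therefore contains no vertex and lies in the residue class of $P$. That
residue class maps into the residue class of $\phi(P)$, because points above
vertices are vertices. We conclude that $r_1\leq\abs{b_P}\leq 1$, which is the
asserted bound for $v(b_P)$.

We also see that no edge lies above $\abs{t}<r_1$. The rest of the leg has
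length $O(n)$. Along it, the local degree is $\abs{H_r}\geq e$, by Lemma
\ref{pgrouplem} (i). So its inverse image has length $O(dn/e)=O(d)$.

\vspace{1ex}\noindent{\sl The part above the maximal disks.}
Let $y\in\Gamma_Y$ with $\phi(y)\notin\Gamma_X$. Then $\phi(y)=\xi_{r_0}$ for a
suitable parameter of a maximal disk. For $r_0<r<1$, let $H_r$ be the
stabilizer of the component of $\phi^{-1}(\Es_r)$ containing $y$. By Lemma
\ref{pgrouplem} (i), the path $(\xi_r)_{r_0\leq r<1}$ has a unique lift
starting at $y$, and the local degree along it is $\abs{H_r}$. We call this
lift the {\sl upward path} from $y$.

We have $H_r\neq 1$ for $r>r_0$, since otherwise $y$ would lie in an open disk.
By Lemma \ref{pgrouplem} (ii), the condition $\abs{H_r}=p^j$ holds on a segment
of length at most $2$. So the upward path has length at most
$\sum_{j\geq 1}2p^{-j}\leq 2$.

At each such point $y$, exactly one branch points upward. Let us descend from
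$y$ inside $\Gamma_Y$ for as long as possible. We arrive at a point of valence
one, which is a vertex of positive genus, and $y$ lies on its upward path.
There are at most $g_n$ such vertices. So the third part has length at most
$2g_n$.
\Endproof

\section{The Higgs field on a disk} \label{higgs}

\subsection{} \label{sen}

We recall the facts we need from $p$-adic Hodge theory. Fix a trivialization of
$\ZZ_p(1)$. Then a unit $f$ on a connected affinoid has a Kummer character
$\kappa_f$, with values in $\ZZ_p$.

A $\ZZ_p$-local system $\LL$ on a smooth rigid curve over $\CC_p$ has a
canonical Higgs field
\[
    \theta:\LL\otimes\hat\OO\to\LL\otimes\hat\OO\otimes\Omega^1
\]
on the pro-\'etale site (\cite{Faltings}, \cite{Pan}; see \cite{RC}, Theorem
1.0.3). For a tangent vector $w$ at a $\CC_p$-point $x$, we let
$\abs{\theta(w)}$ be the norm of $\theta(w)\in{\rm End}(\LL_x\otimes\CC_p)$
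with respect to the lattice $\LL_x\otimes\OO_{\CC_p}$. All suprema below are
taken over $\CC_p$-points.

Let $\TT$ be the affinoid $\abs{T}=1$. A {\sl chart} is a connected affinoid
$\Vs$ with a map $T:\Vs\to\TT$ which is a composition of rational embeddings
and finite \'etale maps. We put $\Pi:=\pi_1(\Vs)$ and $a:=\kappa_T$. We write
$\bar A$ for the completed ring of functions bounded by $1$ on the universal
pro-finite-\'etale cover of $\Vs$.

Let $\rho$ be the representation of $\Pi$ given by $\LL$. A {\sl frame} is a
pair $M\in\GL_N(\bar A[1/p])$, $\Theta\in{\rm M}_N(\OO(\Vs))$ such that
\begin{equation} \label{frameeq}
    \rho(\gamma)\,\gamma(M)=M\exp\big(a(\gamma)\Theta\big)
    \qquad\text{for all }\gamma\in\Pi.
\end{equation}
The following statements are in \cite{RC}, \S 1 and \S 3.
\begin{itemize}
\item[(a)] The Higgs field commutes with pullback along any morphism.
\item[(b)] If $(M,\Theta)$ is a frame, then $\theta(T\partial_T)=\pm M\Theta
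  M^{-1}$.
\item[(c)] Every smooth curve has an \'etale covering by charts on which $\LL$
  has a frame.
\end{itemize}

Now let $\Vs=\TT$ and $A:=\OO_{\CC_p}\langle T^{\pm1}\rangle$. Consider the map
\[
    A/p^j\to H^1(\Pi,\bar A/p^j),\qquad \alpha\mapsto\alpha\,a.
\]
By almost purity, its kernel is killed by the maximal ideal $\mathfrak{m}$ of
$\OO_{\CC_p}$ and its cokernel by $(\zeta_p-1)\mathfrak{m}$ (\cite{Scholze},
Lemmas 4.10, 5.5 and 5.6). We only use the following consequence.
\begin{itemize}
\item[(d)] The kernel of this map is killed by $p$, and its cokernel by $p^2$.
\end{itemize}

We say that $\LL$ has {\sl level $k$} on a connected space if $\LL/p^k$ is
constant there.

\subsection{}

The next lemma is Faltings' approximation argument (\cite{Faltings}), with
explicit constants.

\begin{lem} \label{framelem}
  If $\LL$ has level $k\geq 6$ on $\TT$, then it has a frame with $M\equiv 1$
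  and $\Theta\equiv 0$ modulo $p^{k-2}$.
\end{lem}

\proof Suppose that we have $M\equiv 1$ and $\Theta\equiv 0$ modulo $p^{k-2}$
such that
\[
   M^{-1}\rho(\gamma)\gamma(M)=\exp(a(\gamma)\Theta)+p^l\epsilon(\gamma),
\]
with $l\geq k$ and $\epsilon(\gamma)\in{\rm M}_N(\bar A)$. At the start we take
$M=1$, $\Theta=0$ and $l=k$.

The left hand side and the exponential are cocycles congruent to $1$ modulo
$p^{k-2}$. So $\epsilon$ is an additive cocycle modulo $p^{k-2}$. By (d),
\[
   p^2\epsilon(\gamma)\equiv a(\gamma)\Theta'+(\gamma-1)B\pmod{p^{k-2}},
\]
with $\Theta'\in{\rm M}_N(A)$ and $B\in{\rm M}_N(\bar A)$. Replace $M$ by
$M(1-p^{l-2}B)$ and $\Theta$ by $\Theta+p^{l-2}\Theta'$.

The new left hand side is congruent to $\exp(a\Theta)+p^{l-2}a\Theta'$ modulo
$p^{l+k-4}$. The new exponential is congruent to the same expression modulo
$p^{l+k-5}$, since $v(i!)\leq i-1$. So $l$ has increased by $k-5\geq 1$, and
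the process converges to a frame.
\Endproof

Let $\Es=\Es_1$ be the closed unit disk, and let $\LL$ have level $k$ on
$\Es$. Then $(\rho-1)/p^k$ is a homomorphism modulo $p^k$. By Kummer theory
there are units $f_{ij}$ on $\Es$ such that
\begin{equation} \label{kummereq}
    (\rho-1)_{ij}\equiv p^k\kappa_{f_{ij}}\pmod{p^{2k}},\qquad f_{ij}(0)=1.
\end{equation}

\begin{lem} \label{kummerlem}
  If $k\geq 6$, then at every point of $\Es(\CC_p)$ we have
  \[
    \max\big(\abs{\theta(\partial_t)},\,p^{6-2k}\big)
    =\max\big(p^{-k}\max_{i,j}\abs{f_{ij}'/f_{ij}},\,p^{6-2k}\big).
  \]
\end{lem}

\proof Given $x$, put $T:=t-t(x)+1$. Then $x\in\TT\subset\Es$, and
$T\partial_T=\partial_t$ at $x$. Choose a frame $(M,\Theta)$ on $\TT$ as in
Lemma \ref{framelem}. Since $M\in\GL_N(\bar A)$, property (b) gives
$\abs{\theta(\partial_t)}=\max\abs{\Theta_{ij}(x)}$ at $x$. Writing
$M=1+p^{k-2}B$ and expanding \eqref{frameeq}, we find
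\begin{equation} \label{firstordereq}
   \rho(\gamma)-1\equiv a(\gamma)\Theta-p^{k-2}(\gamma-1)B\pmod{p^{2k-5}}.
\end{equation}

Let $f:=f_{ij}$. We apply the same argument to the character
$\rho_f:=\exp(p^k\kappa_f)$ and obtain a function $\Theta_f\in p^{k-2}A$. The
character $\rho_f$ is the pullback of $\exp(p^ka)$ along $f:\TT\to\TT$, and
$\exp(p^ka)$ has the frame $(1,p^k)$. So (a) and (b) show that
\[
     \abs{\Theta_f(x)}=p^{-k}\abs{f'/f}(x).
\]

By \eqref{kummereq}, we have $\rho_f-1\equiv(\rho-1)_{ij}$ modulo $p^{2k-1}$.
Compare \eqref{firstordereq} for $\rho$ and for $\rho_f$. We see that
$p^{2-k}(\Theta_{ij}-\Theta_f)\,a$ is a coboundary modulo $p^{k-3}$. Now (d)
gives $\Theta_{ij}\equiv\Theta_f$ modulo $p^{2k-6}$, and the lemma follows.
\Endproof

\subsection{}

We come to the central step of the paper.

\begin{prop} \label{senprop}
  Let $\LL$ be a local system on the closed unit disk $\Es$.
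  \begin{enumerate}
  \item[\rm(i)] If $\LL$ has level $k\geq 6$, then
    $\abs{\theta(\partial_t)}\leq p^{-k}$ on $\Es$.
  \item[\rm(ii)] If $\LL$ has level $10$ and $\abs{\theta(\partial_t)}\leq
    p^{-l}$ on $\Es$, for an integer $l\geq 3$, then $\LL$ has level $l-3$ on
    $\Es_{1/p}$.
  \end{enumerate}
\end{prop}

\proof Part (i) follows from Lemma \ref{kummerlem}, because $\abs{f'/f}\leq 1$
for a unit $f$ on $\Es$.

For (ii), suppose that $\LL$ has level $k$ on $\Es_r$, where $r\in p^\QQ$,
$r\leq 1$ and $10\leq k\leq l-4$. Put
\[
     j=j(k):=\min(k-6,\,l-k)\geq 4.
\]
Let $\tau$ be the multiple of $t$ which identifies $\Es_r$ with the unit disk.
Then $\abs{\theta(\partial_\tau)}\leq p^{-l}$. Let $f$ be one of the units
\eqref{kummereq} on $\Es_r$. By Lemma \ref{kummerlem} we have
$\abs{f'/f}\leq p^{-j}$. Hence
\[
     \log f=\sum_{i\geq 1}c_i\,\frac{\tau^i}{i},\qquad v(c_i)\geq j.
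\]

For integers $w\geq 0$ and $i\geq 1$ we have $ip^{-w}-v(i)\geq 1-w$. This is
clear if $v(i)<w$, and otherwise it follows from $p^{v(i)-w}\geq 1+v(i)-w$. We
take $w=j-2$. On the disk $v(\tau)\geq p^{2-j}$ the series $\log f$ then
converges, and all its terms have valuation at least $3$. So $\exp(p^{-1}\log
f)$ converges there, and $f$ is a $p$th power. By \eqref{kummereq}, $\LL$ has
level $k+1$ on this smaller disk.

We carry out this step for $k=10,\ldots,l-4$. In total, $-\log_pr$ increases by
\[
   \sum_kp^{2-j(k)}\leq\sum_{k\geq 10}2^{8-k}+\sum_{k\leq l-4}2^{2-l+k}=1.
\]
This proves (ii).
\Endproof

\subsection{}

Theorem \ref{diskthm} now follows quickly. Put $R:=R_n(x)$. The map
$\phi:\Ds_y\to\Ds_x$ is \'etale. So $dt/ds$ is a unit on $\Ds_y$, and its
absolute value is constant, equal to $R$. Moreover, $\phi(\Ds_y)$ contains the
disk $\abs{t}<R$.

The local system $\phi^*\LL$ has level $n$. Applying Proposition \ref{senprop}
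(i) to the closed subdisks of $\Ds_y$, we see that its Higgs field has norm at
most $p^{-n}$ on $\partial_s$. By (a), this means that
$R\,\abs{\theta(\partial_t)}\leq p^{-n}$ on $\phi(\Ds_y)$. Hence $R\leq r_n(x)$.

Conversely, let $r<r_n(x)$ with $r\in p^\QQ$. We identify
$\Es_{r/p^3}\subset\Ds_x$ with the unit disk. On it, the Higgs field has norm
at most $p^{-n-3}$. By Proposition \ref{senprop} (ii), $\phi$ splits over
$\Es_{r/p^4}$. So $\phi$ has a section through $y$ over the open disk
$\abs{t}<r/p^4$. By Lemma \ref{schwarzlem}, this section takes its values in
$\Ds_y$. It follows that $\abs{ds/dt}\leq p^4/r$ at $x$, i.e.\ $R\geq r/p^4$.
\Endproof

\section{The zeroes of the Higgs field} \label{zeroes}

\subsection{}

For $x\in U(\CC_p)$, put $\norm{\theta}(x):=\abs{\theta(\partial_t)}$, where $t$
is a parameter for $\Ds_x$. This is the norm of $\theta$ with respect to the
stable metric. By Proposition \ref{senprop} (i), it is at most $p^{-10}$.

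\begin{prop} \label{zeroprop}
  Suppose that $\theta\neq 0$, which is always the case if $S\neq\emptyset$.
  Then $\theta$ has finitely many zeroes $z\in U(\CC_p)$. There are integers
  $m_z\geq 1$ and small open disks $\Bs_z\ni z$, with parameters $t_z$
  vanishing at $z$, such that
  \[
     \norm{\theta}\asymp\abs{t_z}^{m_z}\ \text{ on }\Bs_z,\qquad
     \norm{\theta}\asymp 1\ \text{ outside }\bigcup_z\Bs_z.
  \]
\end{prop}

This defines the multiplicities $m_z$. By (a), they descend from $U_{10}$ to
the curve with which we started in \S 1.

\vspace{1ex}
\proof We first look near a cusp, with parameter $t$ for its residue class. Its
local monodromy is generated by a matrix $J=1+p^kb$, with $k\geq 10$ and
$b\not\equiv 0$ modulo $p$. Over a small punctured disk the cover $U_{2k}\to U$
is a union of Kummer covers, as we saw in \S \ref{lengths}. So there
$\rho\equiv J^{\kappa_t}$ modulo $p^{2k}$, for a suitable generator $J$.

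Let $x$ be a point of this punctured disk, and write $t=t(x)(1+p\tau)$. On the
closed disk $\abs{\tau}\leq 1$, we may take $f_{ij}=(1+p\tau)^{b_{ij}}$ in
\eqref{kummereq}. Since $k+1<2k-6$, Lemma \ref{kummerlem} gives
$\abs{\theta(\partial_\tau)}=p^{-k-1}$. Thus $\norm{\theta}(x)=p^{-k}$ for all
$x$ near the cusp.

By (c), we can cover $U$ by the images of charts $\Vs$ with frames
$(M,\Theta)$. The matrices $M^{\pm1}$ are bounded, and the stable metric is
continuous. So (b) shows that $\norm{\theta}\asymp\max\abs{\Theta_{ij}}$ on
$\Vs$.

On each chart, either $\Theta=0$ or the $\Theta_{ij}$ generate the ideal of an
effective divisor. Two charts of different kinds have disjoint images, because
a nonempty open set contains infinitely many $\CC_p$-points. Since $U$ is
connected and $\theta\neq 0$, all charts are of the second kind. Finitely many
of them cover the complement of small disks around the cusps. The proposition
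follows.
\Endproof

\subsection{} \label{energy}

We now prove Proposition \ref{keyprop} (ii). Theorem \ref{diskthm} and
\eqref{radiuseq} give
\begin{equation} \label{sandwicheq}
     -\log_pr_n\leq u_n\leq-\log_pr_n+4\qquad\text{on }U(\CC_p).
\end{equation}
We have $p^{-n}\leq r_n\leq 1$, and $U(\CC_p)$ is dense in $X\an$. So $0\leq
u_n\leq n+4$ everywhere. As $2\mu_X+\Delta u_n$ is a positive measure of mass
$2\chi$, this gives the first assertion. If $\theta=0$, then $r_n=1$ and
$\E_n(\iota)\leq 8\chi$, as required.

Suppose that $\theta\neq 0$. We choose the disks $\Bs_z$ such that they lie in
pairwise disjoint closed subdisks of the maximal disks. For $\alpha>0$, define
a piecewise linear function $h_{z,\alpha}$ on $X\an$ by
\[
    h_{z,\alpha}:=\min(v(t_z),\alpha)\ \text{ on }\Bs_z,\qquad
    h_{z,\alpha}:=0\ \text{ elsewhere}.
\]
Let $\xi_z(\alpha)$ be the boundary point of the disk $v(t_z)\geq\alpha$, and
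let $\xi_z(0)$ be the boundary point of $\Bs_z$. Then $\Delta
h_{z,\alpha}=[\xi_z(0)]-[\xi_z(\alpha)]$.

By Proposition \ref{zeroprop}, we have $r_n\asymp p^{-n}$ outside the disks
$\Bs_z$. For $x\in\Bs_z$ and $n$ large, $r_n(x)$ is within a bounded factor of
the solution $r$ of
\[
    r\cdot\max(\abs{t_z(x)},r)^{m_z}=p^{-n}.
\]
This solution satisfies $-\log_pr=n-m_z\min\big(v(t_z(x)),\,n/(m_z+1)\big)$. So
\eqref{sandwicheq} and continuity show that
\begin{equation} \label{modeleq}
    u_n=\tilde u_n+O(1)\ \text{ uniformly on }X\an,\qquad
    \tilde u_n:=n-\sum_zm_z\,h_{z,\,n/(m_z+1)}.
\end{equation}

The function $\tilde u_n$ equals $n$ on the support of $\mu_X$. Hence
\[
   \E(\tilde u_n)=2\chi n+\int\tilde u_n\,\Delta\tilde u_n
     =2\chi n-n\sum_z\frac{m_z^2}{m_z+1}=6\chi\,c(\theta)\,n.
\]
By the symmetry of $\Delta$,
\[
   \E(u_n)-\E(\tilde u_n)=\int(u_n-\tilde u_n)\,
       \big((\mu_X+\Delta u_n)+(\mu_X+\Delta\tilde u_n)\big).
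\]
The first measure is positive of mass $\chi$. The second has total variation at
most $\chi+2\sum m_z$. So the difference is $O(1)$, by \eqref{modeleq}. This
proves Proposition \ref{keyprop} (ii).

It remains to see that $c(\theta)>1/6$. Put $\alpha:=n/(1+\max m_z)$ and
$h:=\sum_zh_{z,\alpha}$. Then $0\leq h\leq\alpha$, and $h$ vanishes on the
support of $\mu_X$. Therefore
\[
   \alpha\chi\geq\int h\,(\mu_X+\Delta u_n)=\int u_n\,\Delta h
      =\alpha\sum_zm_z+O(1).
\]
Letting $n\to\infty$, we get $\sum m_z\leq\chi$. Hence $\sum
m_z^2/(m_z+1)<\chi$, and $c(\theta)>1/6$. Theorem \ref{mainthm} is now
completely proved.
\Endproof

\subsection{}

Finally, we prove Corollary \ref{geomcor}. The family $f$ is defined over a
number field, and hence so is the tower.

Fix $\iota$. Liu and Zhu attach a Higgs bundle to a local system on a curve
over a finite extension of $\QQ_p$. For $R^if_*\ZZ_p$ it is the sum of the
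Hodge bundles $R^{i-j}f_*\Omega^j_{Z/U}$ with the field ${\rm gr}\,\nabla$, up
to Tate twists (\cite{LZ}, Theorem 2.1 (v)). Locally on the pro-\'etale site,
their Higgs field is conjugate to $\pm\theta_\iota$ by an invertible matrix
over $\hat\OO$ (\cite{LZ}, Theorem 2.1 (ii), and \cite{RC}, \S 3.5). So
$\theta_\iota$ and ${\rm gr}\,\nabla$ have the same zeroes, with the same
multiplicities.

If ${\rm gr}\,\nabla$ were zero, the monodromy would preserve a lattice and the
positive definite Hodge form, and $\rho$ would have finite image. So
$c(\theta_\iota)$ is given by \eqref{ceq} for every $\iota$, and Theorem
\ref{mainthm} applies. The last assertion holds because ${\rm gr}\,\nabla$ is
the derivative of the period map.
\Endproof

\end{document}
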